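\documentclass[12pt]{amsproc}

\usepackage[english]{babel}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lema}[teor]{Lemma}
\newtheorem{coro}[teor]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\mathscr{U}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\usim}{\stackrel{u}{\sim}}

\begin{document}

\title[Finite dimensional spaces of type $\PP_\lambda$]
{On finite dimensional Banach spaces of type $\PP_\lambda$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the finite dimensional $\PP_\lambda$ problem has a negative
answer: there are $n$-dimensional Banach spaces with uniformly bounded
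projection constants whose Banach-Mazur distances to $\ell_\infty^n$ tend to
infinity. The distances can be made larger than any prescribed power of
$\log n$. The examples also show the following: (i) A bound on the projection
constant of an $n$-dimensional space does not provide a good embedding into
$\ell_\infty^N$ with $N$ proportional to $n$. (ii) The quotient of
$\ell_\infty^{n+l}$ by a good copy of $\ell_\infty^l$ can be far from
$\ell_\infty^n$. (iii) Although every complemented subspace of a $C$-space has
an ultrapower isomorphic to a $C$-space, the corresponding statement for
ultraproducts of projections and ultraproducts of isomorphisms is false.
\end{abstract}

\maketitle

\section{Introduction}

Much of the isomorphic theory of $\mathscr L_\infty$-spaces is concerned with
one question: to what extent does a complemented subspace of a space of
continuous functions resemble a space of continuous functions? This paper deals
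with its local form. A Banach space is a $\PP_\lambda$-space if it is the range
of a projection of norm at most $\lambda$ in every Banach space that contains
it. By the Nachbin-Goodner-Kelley theorem, $\ell_\infty^n$ is the only
$n$-dimensional $\PP_1$-space. The \emph{finite dimensional $\PP_\lambda$
problem}, which has been around since the sixties, asks whether the following
statement is true.
\begin{itemize}
\item[$\bigstar$] There is a function $f$ such that
$d(E,\ell_\infty^n)\leq f(\lambda)$ for every $n$ and every $n$-dimensional
$\PP_\lambda$-space $E$.
\end{itemize}

It is listed as open in the recent survey by Lassak and Szarek
\cite[Problem 23]{LS}. Several results speak in its favour:
\begin{itemize}
\item[(a)] It holds when $\lambda$ is close enough to $1$ (Zippin
\cite{zippin}). For recent quantitative work in this direction see
\cite{DL,kobos,linear}.

\item[(b)] It holds if $f$ is allowed to depend on the unconditional basis
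constant of $E$ as well (Lindenstrauss and Pe\l czy\'nski \cite{LP}).

\item[(c)] A finite dimensional $\PP_\lambda$-space contains a good copy of
$\ell_\infty^k$ with $k$ proportional to its dimension (Bourgain
\cite{bourgain}).

\item[(d)] Its analogue for ultrapowers is true. Stern \cite{stern} asserted
that a complemented subspace of a $C(K)$-space has an ultrapower isomorphic to
a $C(K)$-space. Avil\'es, Cabello S\'anchez, Castillo, Gonz\'alez and Moreno
\cite{accgm} found that the argument rested on a false lemma and gave a proof
for spaces isomorphic to their squares. The general case follows from theirs,
as we note in Proposition~\ref{external}.
\end{itemize}

We shall show that $\bigstar$ is false. Our main result, Theorem~\ref{main},
gives for every $\delta>0$ a constant $\lambda$ and, for all large $n$, an
$n$-dimensional $\PP_\lambda$-space $E$ such that
\[
K^3N\geq n(\log n)^{\delta}
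\]
whenever $E$ is $K$-isomorphic to a subspace of $\ell_\infty^N$. In particular
$d(E,\ell_\infty^n)\geq(\log n)^{\delta/3}$.

We work in the dual setting, with complemented subspaces of $\ell_1^N$, and the
plan is as follows. Section~\ref{pre} fixes the notation. Section~\ref{haag}
starts from a stochastic $4\times4$ matrix of rank $3$. Out of it we build a
Markov chain whose transition matrix $S$ after $T$ steps factors well through
$\ell_1^N$ only if $N$ is much larger than $T$ times the rank of $S$. The chain
records its history in a group of large girth, and this is what keeps the
obstruction alive for a long time (Proposition~\ref{finite}). In
Section~\ref{proj} we show that $S$ does factor well through a well
complemented subspace of $\ell_1$ whose dimension is below that threshold
(Proposition~\ref{X}). The state of the chain consists of $m$ registers, each
of which can be compressed at the price of a constant factor in the norm.
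Compressing all of them at once has a price exponential in $m$. So we let the
$i$-th register move at the time scale $2^i$, and we use a Littlewood-Paley
decomposition in time to compress one register per scale. The prices then do
not accumulate. The two halves are put together in Section~\ref{cube}.
Section~\ref{open} returns to ultraproducts and collects some open problems.

The proof of Theorem~\ref{main} is elementary and self-contained. It borrows
ideas from the study of the nonnegative rank, from harmonic analysis on free
groups and from the theory of Besov spaces; each is credited where it appears.

\section{Preliminaries}\label{pre}

\subsection{Banach spaces}
We use real scalars. We write $d(X,Y)$ for the Banach-Mazur distance,
$X\sim Y$ for linear isomorphism, and $\oplus_1$, $\oplus_\infty$ for direct
sums with the sum and the maximum norm. If $X$ is the range of a projection of
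norm at most $\lambda$ on $\ell_1^N$, then the identity of $X^*$ factors
through $\ell_\infty^N$ with constant $\lambda$. Hence $X^*$ is a
$\PP_\lambda$-space, by the Hahn-Banach theorem.

\subsection{Matrices}
Let $\Omega,\Omega'$ be finite sets. An operator
$S:\ell_1(\Omega)\to\ell_1(\Omega')$ is identified with the matrix given by
$Se_x=\sum_yS(y,x)e_y$, so that $\|S\|=\max_x\sum_y|S(y,x)|$. We call $S$
stochastic if its entries are nonnegative and each column adds up to $1$, and
doubly stochastic if the rows also do. We identify
$\ell_1(\Omega)\otimes\ell_1(\Omega')$ with $\ell_1(\Omega\times\Omega')$; then
$\|S\otimes S'\|=\|S\|\|S'\|$.

\subsection{Free groups and their finite quotients}\label{girth}
Let $\F$ be the free group on finitely many generators
$(\theta_z)_{z\in\Sigma}$, and let $|h|$ be the length of the reduced word
$h\in\F$. There is a constant $C$, depending only on $|\Sigma|$, with the
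following property: for every $R\in\N$ there is a finite quotient $H$ of $\F$,
with $\log|H|\leq CR$, in which no $h\in\F$ with $1\leq|h|\leq R$ becomes
trivial. Here is the usual argument, as in Margulis \cite{margulis}. Realize
$\F$ as a subgroup of $SL_2(\Z)$. For a suitable integer $c$, the words of
length at most $R$ have entries bounded by $c^R$, and it suffices to reduce
modulo $c^R+2$.

\subsection{Ultraproducts}
These are needed only in Section~\ref{open}, where we follow the notation of
\cite{accgm}. Thus $[X_n]_\U$ and $[T_n]_\U$ are ultraproducts of spaces and of
operators, and $X_\U$ is an ultrapower. We write $X\usim Y$ if some ultrapower
of $X$ is isomorphic to some ultrapower of $Y$. The same ultrafilter can then
be used for both spaces, and $\usim$ is an equivalence relation
\cite[Lemma 4.1]{accgm}. A $C$-space is a space isometric to some $C(K)$, and
an $M$-space is a closed sublattice of some $C(K)$.

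\section{Around Haagerup's inequality}\label{haag}

In this Section $p=4/3$, the exponent conjugate to $4$.

\begin{definition}
If $S$ is a matrix with nonnegative entries, $\Lambda(S)$ is the least constant
such that
\[
\sum_{x,y}S(y,x)^{1/4}a(x)b(y)\leq\Lambda(S)\|a\|_p\|b\|_p
\]
for all nonnegative, finitely supported $a$ and $b$. In other words,
$\Lambda(S)$ is the norm from $\ell_p$ to $\ell_4$ of the entrywise fourth root
of $S$.
\end{definition}

Clearly $\Lambda(\Id)=1$. As is customary with hypercontractive estimates,
\begin{equation}\label{tensor}
\Lambda(S\otimes S')\leq\Lambda(S)\Lambda(S').
\end{equation}
Indeed, let $\Phi,\Phi'$ be the fourth roots and put $c=(\Phi\otimes\Id)a$. By
Minkowski's inequality,
\begin{align*}
\|(\Phi\otimes\Phi')a\|_4
&\leq\Lambda(S')\Big(\sum_y\|c(y,\cdot)\|_p^4\Big)^{1/4}\\
&\leq\Lambda(S')\Big(\sum_{x'}\|c(\cdot,x')\|_4^p\Big)^{1/p}
\leq\Lambda(S')\Lambda(S)\|a\|_p.
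\end{align*}

The next lemma is our only tool for proving that a space is far from
$\ell_1^n$. It is a relative of the rectangle and common information bounds for
the nonnegative rank \cite{BP,YT}. Notice that the factors are allowed to have
negative entries.

\begin{lema}\label{factor}
Let $S$ be a stochastic operator on $\ell_1(\Omega)$, with $\Omega$ finite. If
$S=BA$, where $A:\ell_1(\Omega)\to\ell_1^N$ and $B:\ell_1^N\to\ell_1(\Omega)$,
then
\[
|\Omega|\leq N\,\Lambda(S)^4\big(\|A\|\|B\|\big)^3.
\]
\end{lema}

\begin{proof}
Put $\alpha_l=\sum_x|A(l,x)|$, so that $\sum_l\alpha_l\leq|\Omega|\|A\|$. Since
$t\mapsto t^{3/4}$ is subadditive, we have
$S(y,x)^{3/4}\leq\sum_l|A(l,x)|^{3/4}|B(y,l)|^{3/4}$. Therefore
\begin{align*}
|\Omega|=\sum_{x,y}S(y,x)
&\leq\sum_{l=1}^N\sum_{x,y}S(y,x)^{1/4}|A(l,x)|^{3/4}|B(y,l)|^{3/4}\\
&\leq\Lambda(S)\|B\|^{3/4}\sum_{l=1}^N\alpha_l^{3/4}
\leq\Lambda(S)N^{1/4}\big(|\Omega|\|A\|\|B\|\big)^{3/4},
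\end{align*}
and the result follows.
\end{proof}

Let $M_0$ be the doubly stochastic matrix indexed by $\Z_4$ with $M_0(y,x)=1/2$
if $y-x\in\{0,1\}$ and $M_0(y,x)=0$ otherwise. Its kernel is spanned by
$(1,-1,1,-1)$, so its rank is $3$. It is the standard example of a matrix whose
nonnegative rank exceeds its rank; see \cite{CR}. What matters in the following
estimate is that $35/27<4/3$.

\begin{lema}\label{square}
$\Lambda(M_0)^4\leq35/27$.
\end{lema}

\begin{proof}
For $u,v\geq0$, the inequality between the arithmetic and geometric means gives
\[
4u^9v^3\leq\tfrac{8}{27}u^{12}+3\cdot\tfrac32u^8v^4,\qquad
6u^6v^6\leq3(u^8v^4+u^4v^8).
\]
Expanding the fourth power, we get
\[
(u^3+v^3)^4\leq\tfrac{35}{27}(u^{12}+v^{12})+\tfrac{15}{2}(u^8v^4+u^4v^8).
\]
Given $a\geq0$ on $\Z_4$, write $a(x)=u_x^3$. As
$\frac{15}4\leq3\cdot\frac{35}{27}$,
\begin{align*}
\sum_y\Big(\sum_xM_0(y,x)^{1/4}a(x)\Big)^4
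&=\frac12\sum_y(u_y^3+u_{y-1}^3)^4\\
&\leq\frac{35}{27}\sum_xu_x^{12}+\frac{15}4\sum_{x\neq y}u_x^8u_y^4
\leq\frac{35}{27}\Big(\sum_xu_x^4\Big)^3,
\end{align*}
where the second sum in the middle is over ordered pairs. The last expression
is $\frac{35}{27}\|a\|_p^4$.
\end{proof}

From now on $k$ is a positive integer and
\[
\Sigma=\Z_4^k,\qquad M=M_0^{\otimes k},\qquad\gamma=(35/27)^k.
\]
Thus $M$ is doubly stochastic, it has rank $3^k$, and $\Lambda(M)^4\leq\gamma$.
Let $\F$ be the free group on $(\theta_z)_{z\in\Sigma}$.

We now describe the Markov chain. Fix $m,T\in\N$ and a \emph{schedule}, that
is, a map $i:\{1,\dots,T\}\to\{1,\dots,m\}$. Let $G$ be either $\F$ or a
quotient of $\F$. A state is a pair $(x,h)\in\Sigma^m\times G$, and we think of
$x_1,\dots,x_m$ as the contents of $m$ registers. At time $t$ the chain draws a
letter $z\in\Sigma$ with probability $M(z,x_{i(t)})$, writes it in the register
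$i(t)$ in place of $x_{i(t)}$, and replaces $h$ by $h\theta_z$. We denote by
$S_G$ the stochastic matrix that gives the transition from time $0$ to time
$T$.

The proof of the next lemma adapts that of Haagerup's inequality
\cite{haagerup}. The point is that $\gamma$ is paid once for each register, and
not once for each step.

\begin{lema}\label{tree}
$\Lambda(S_\F)\leq(T+1)\gamma^{m/4}$.
\end{lema}

\begin{proof}
A trajectory $\omega$ is given by an initial state $(x^0,h_0)$ and letters
$z_1,\dots,z_T$. Let $(x^t,h_t)$ be its state at time $t$, and let
$w(\omega)=\prod_{t=1}^TM(z_t,x^{t-1}_{i(t)})$ be its weight. Since
$h_0^{-1}h_T=\theta_{z_1}\cdots\theta_{z_T}$ is a reduced word, a trajectory is
determined by its first and last states. So we have to estimate
\begin{equation}\label{paths}
\sum_\omega w(\omega)^{1/4}a(x^0,h_0)b(x^T,h_T).
\end{equation}
The points $h_0,\dots,h_T$ form a geodesic in the Cayley tree of $\F$. Hence
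there is $j\in\{0,\dots,T\}$ such that $|h_t|=|h_j|+|t-j|$ for all $t$. It
suffices to show that the trajectories with a given $j$ contribute at most
$\gamma^{m/4}\|a\|_p\|b\|_p$ to (\ref{paths}).

Fix $j$ and put $J=\{i(t):t>j\}$. By a \emph{past} we mean a tuple
$\xi=(x^0,z_1,\dots,z_j)$. It determines $e(\xi)=x^j$ and the weight
$w^-(\xi)=\prod_{t\leq j}M(z_t,x^{t-1}_{i(t)})$. By a \emph{future} we mean a
tuple of letters $\eta=(z_{j+1},\dots,z_T,(y_i)_{i\notin J})$, where the $y_i$
are the contents of the registers that are not written after time $j$. It
determines $x^T$. Define $s(\eta)\in\Sigma^m$ as follows: $s(\eta)_i=y_i$ for
$i\notin J$, while for $i\in J$ it is the first letter written in the register
$i$ after time $j$. Let $w^+(\eta)$ be the product of the numbers
$M(z_t,z_{t'})$ over all pairs $j<t'<t$ of consecutive times at which one and
the same register is written. As $M$ is doubly stochastic,
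\begin{equation}\label{ones}
\sum_{e(\xi)=u}w^-(\xi)=\sum_{s(\eta)=u}w^+(\eta)=1\qquad(u\in\Sigma^m).
\end{equation}
A trajectory is determined by $v=h_j$, its past $\xi$ and its future $\eta$,
and
\[
w(\omega)=w^-(\xi)\,M_J(s(\eta),e(\xi))\,w^+(\eta).
\]
Here $M_J$ is the tensor product which has $M$ in the places $i\in J$ and $\Id$
in the others. By (\ref{tensor}), $\Lambda(M_J)\leq\gamma^{m/4}$.

For $v\in\F$ and $u\in\Sigma^m$ put
\begin{align*}
a_v(u)&=\sum_{e(\xi)=u}w^-(\xi)^{1/4}
   a(x^0,v\theta_{z_j}^{-1}\cdots\theta_{z_1}^{-1}),\\
b_v(u)&=\sum_{s(\eta)=u}w^+(\eta)^{1/4}
   b(x^T,v\theta_{z_{j+1}}\cdots\theta_{z_T}),
\end{align*}
where we keep only those terms in which the displayed group element has length
$|v|+j$ in the first sum, and length $|v|+T-j$ in the second. For these terms
there is no cancellation, so the argument of $a$ determines the pair $(v,\xi)$
and the argument of $b$ determines the pair $(v,\eta)$. H\"older's inequality
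and (\ref{ones}) now give
\[
\sum_v\|a_v\|_p^p\leq\|a\|_p^p,\qquad\sum_v\|b_v\|_p^p\leq\|b\|_p^p.
\]
The contribution of our trajectories to (\ref{paths}) is
\[
\sum_v\sum_{u,u'}M_J(u',u)^{1/4}a_v(u)b_v(u')
\leq\gamma^{m/4}\sum_v\|a_v\|_p\|b_v\|_p
\leq\gamma^{m/4}\|a\|_p\|b\|_p,
\]
by the Cauchy-Schwarz inequality and the fact that $p\leq2$.
\end{proof}

The estimate passes to finite quotients of large girth, because the extremal
vectors are concentrated on small balls.

\begin{prop}\label{finite}
Let $H$ be a finite quotient of $\F$ in which no $h\in\F$ with
$1\leq|h|\leq3T^2$ becomes trivial. Then
$\Lambda(S_H)\leq4^k(T+1)\gamma^{m/4}$.
\end{prop}

\begin{proof}
Write $\Lambda=\Lambda(S_H)$ and $\Lambda_0=(T+1)\gamma^{m/4}$. We may assume
that $\Lambda\geq\Lambda_0$. Let $\Phi$ be the entrywise fourth root of $S_H$.
Choose $a,b\geq0$ with $\|a\|_p=\|b\|_p=1$ and $\langle\Phi a,b\rangle=\Lambda$.
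By the case of equality in H\"older's inequality,
\begin{equation}\label{euler}
\Phi a=\Lambda b^{1/3},\qquad\Phi^*b=\Lambda a^{1/3}.
\end{equation}
The entries of $\Phi$ are at most $1$, and each row and each column has at most
$D=|\Sigma|^T$ nonzero entries. Hence
\[
1\leq\|\Phi a\|_4^4\leq D^4\|a\|_4^4\leq D^4\|a\|_\infty^{8/3},
\]
and there is a state $(x,o)$ with $a(x,o)\geq D^{-2}$.

Let $H_j$ be the set of those $h\in H$ for which $o^{-1}h$ is the image of a
word of length at most $jT$. Let $a_j,b_j$ be the products of $a,b$ with the
characteristic function of $\Sigma^m\times H_j$. For $h\in H_T$ there is a
unique $\tilde h\in\F$ of length at most $T^2$ whose image is $o^{-1}h$. If
$h,h'\in H_T$ and $g$ is a word of length $T$, then $hg=h'$ in $H$ if and only
if $\tilde hg=\tilde h'$ in $\F$, since $2T^2+T\leq3T^2$. So the restriction of
$S_H$ to $\Sigma^m\times H_T$ is a submatrix of $S_\F$, and Lemma~\ref{tree}
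applies to it. In $T$ steps the group coordinate is multiplied by a word of
length $T$. Thus, for $0\leq j<T$, (\ref{euler}) yields
\[
\Lambda\|b_j\|_p^{4/3}=\langle\Phi a,b_j\rangle
=\langle\Phi a_{j+1},b_j\rangle\leq\Lambda_0\|a_{j+1}\|_p\|b_j\|_p,
\]
and likewise with the roles of $a$ and $b$ exchanged. The numbers
$c_j=\max(\|a_j\|_p,\|b_j\|_p)$ therefore satisfy
$c_{j+1}\geq(\Lambda/\Lambda_0)c_j^{1/3}$. Since $\Lambda\geq\Lambda_0$,
$c_0\geq D^{-2}$ and $2T\leq3^T$, we conclude that
\[
1\geq c_T\geq\frac{\Lambda}{\Lambda_0}\,c_0^{\,3^{-T}}
\geq\frac{\Lambda}{\Lambda_0}|\Sigma|^{-2T3^{-T}}
\geq\frac{\Lambda}{4^k\Lambda_0}.\qedhere
\]
\end{proof}

\section{A projection of small rank}\label{proj}

The construction in this Section is modelled on the representation of a Besov
space as a retract of $\ell_1(L_1)$; see \cite[Section 6.4]{BL}. We need a
Calder\'on reproducing formula whose kernels act with a delay. The telescoping
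identity that produces it is the one used by Rychkov \cite{rychkov}.

For a polynomial $\varphi$ in the variable $\zeta$, let $\|\varphi\|$ be the sum
of the absolute values of its coefficients. This norm is submultiplicative. Put
$d_0=0$ and $d_\mu=2^\mu$ for $\mu\geq1$.

\begin{lema}\label{poly}
For every $r\in\N$ there are a constant $C_r$ and real polynomials
$\sigma_{j,\mu},\tau_{j,\mu}$, defined for all integers $0\leq\mu\leq j$, such
that:
\begin{enumerate}
\item $\sum_{\mu=0}^j\sigma_{j,\mu}\tau_{j,\mu}=1$ and
$\sigma_{j,j}(1)=\tau_{j,j}(1)=1$. In particular $\sigma_{0,0}=\tau_{0,0}=1$.
\item $\sigma_{j,\mu}$ and $\tau_{j,\mu}$ are divisible by $\zeta^{d_\mu}$, and
their degrees are at most $4r^22^\mu$ and $12r^22^\mu$, respectively.
\item $\|\sigma_{j,\mu}\tau_{j',\nu}\|\leq C_r2^{-r|\mu-\nu|}$ whenever
$|j-j'|\leq1$.
\end{enumerate}
\end{lema}

\begin{proof}
Let $\varphi_0=1$ and, for $\mu\geq1$,
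\[
\varphi_\mu=1-(1-\chi_\mu^r)^r,\qquad\text{where}\quad
\chi_\mu=2^{-\mu}\sum_{2^\mu\leq s<2^{\mu+1}}\zeta^s.
\]
Then $\varphi_\mu$ is divisible by $\zeta^{d_\mu}$, its degree is at most
$r^22^{\mu+1}$, and $\varphi_\mu(1)=1$. For $\mu\geq1$ it is the product of
$\chi_\mu^r$ and a polynomial of norm at most $2^r$. Also, $\|\chi_\mu\|=1$ and
$\|(1-\zeta)\chi_\mu\|=2^{1-\mu}$, while
$\|(1-\chi_\mu^r)/(1-\zeta)\|\leq r2^{\mu+1}$ because $\chi_\mu^r$ is a convex
combination of monomials of degree at most $r2^{\mu+1}$. So for all $\mu\geq0$
we have $\|\varphi_\mu\|\leq2^r$, the polynomial $1-\varphi_\mu$ is divisible
by $(1-\zeta)^r$, and
\begin{equation}\label{phi}
\|(1-\zeta)^r\varphi_\mu\|\leq4^r2^{-r\mu},\qquad
\Big\|\frac{1-\varphi_\mu}{(1-\zeta)^r}\Big\|\leq(2r)^r2^{r\mu}.
\end{equation}

Given $\mu\leq j$, put $\psi=\varphi_{\mu+1}$ if $\mu<j$ and $\psi=0$ if
$\mu=j$, and define
\[
\sigma_{j,\mu}=\varphi_\mu-\psi,\qquad
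\tau_{j,\mu}=(\varphi_\mu+\psi)(2-\varphi_\mu^2-\psi^2).
\]
Then $\sigma_{j,\mu}\tau_{j,\mu}=(1-\psi^2)^2-(1-\varphi_\mu^2)^2$, which gives
(1). Property (2) is clear.

In the rest of the proof, $C$ and all bounds depend only on $r$. Let $f$ be
$\sigma_{j,\mu}$ or $\tau_{j,\mu}$. Then $f$ is a combination of $\varphi_\mu$
and $\psi$ whose coefficients are polynomials of bounded norm. It is also such
a combination of $1-\varphi_\mu$ and $1-\psi$. By (\ref{phi}),
\[
\|f\|\leq C,\qquad\|(1-\zeta)^rf\|\leq C2^{-r\mu},\qquad
\Big\|\frac{f}{(1-\zeta)^r}\Big\|\leq C2^{r\mu}\ \text{ if }\mu<j.
\]
The first estimate proves (3) when $|\mu-\nu|\leq1$. If $\nu\geq\mu+2$, then
$\mu\leq j'-2<j$, and we apply the third estimate to $\sigma_{j,\mu}$ and the
second to $\tau_{j',\nu}$. The case $\mu\geq\nu+2$ is symmetric.
\end{proof}

We now choose the parameters of the chain. Put $W=\ell_1(\Sigma)$ and
$F=\ell_1^{3^k}$. Since $M$ has rank $3^k$, we can write
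\[
M=UV,\qquad V:W\to F,\quad U:F\to W.
\]
Let $\kappa=\max(1,\|U\|,\|V\|)$ and fix $r\in\N$ with $2^r\geq2\kappa$. These
objects depend only on $k$. Given $m\in\N$, set
\begin{equation}\label{ruler}
T=16r^22^m,\qquad i(t)=\min\big(m,\,1+v_2(t)\big),
\end{equation}
where $2^{v_2(t)}$ is the largest power of $2$ that divides $t$.

\begin{prop}\label{X}
There is $\lambda\geq1$, depending only on $k$, with the following property.
For every $m\in\N$ and every finite quotient $H$ of $\F$, if the chain runs
according to \emph{(\ref{ruler})}, there is a Banach space $X$ such that:
\begin{enumerate}
\item $\dim X=(T+1)3^{km}|H|$.
\item $X$ is the range of a projection of norm at most $\lambda$ on a finite
dimensional $\ell_1$-space.
\item $S_H=BA$ for some $A:\ell_1(\Sigma^m\times H)\to X$ and
$B:X\to\ell_1(\Sigma^m\times H)$ with $\|A\|\leq\lambda$ and $\|B\|\leq1$.
\item $d(X\oplus_1\ell_1^l,\ell_1^{\dim X+l})\leq9\lambda^4$ for some $l\in\N$.
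\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1. The chain in several formats.}
Consider the spaces $R_1\otimes\dots\otimes R_m\otimes\ell_1(H)$ in which each
register $R_i$ is either $W$ (\emph{wide}) or $F$ (\emph{narrow}). All of them
are $\ell_1$-spaces. We single out
\[
Y_\mu=W^{\otimes\mu}\otimes F^{\otimes(m-\mu)}\otimes\ell_1(H)
\qquad(0\leq\mu\leq m).
\]
When the register $i$ is wide, let $\Theta_i$ be the isometry which acts as
$e_z\otimes e_h\mapsto e_z\otimes e_{h\theta_z}$ on $R_i\otimes\ell_1(H)$ and as
the identity on the other registers. A \emph{move} of the register $i$ is the
composition of the following operators, in this order:
\begin{itemize}
\item $M$ on $R_i$ if this register is wide, or $U$ on $R_i$ if it is narrow;
\item $\Theta_i$;
\item $\Id$ on $R_i$ if we want to leave it wide, or $V$ on $R_i$ if we want to
leave it narrow.
\end{itemize}
If $S_t$ is the move of the register $i(t)$ from $Y_m$ to $Y_m$, then
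$S_H=S_T\cdots S_1$.

Let $I=(t,t+s]$ be an interval of integers, with $0\leq t\leq t+s\leq T$. Call
a register \emph{active} in $I$ if it is $i(t')$ for some $t'\in I$. The
schedule has two properties, for $0\leq\rho\leq m$. First, if $s\geq d_\rho$,
then all the registers $i\leq\rho$ are active, because $I$ contains an integer
congruent to $2^{i-1}$ modulo $2^i$. Second, at most $s2^{-\rho}+1$ registers
$i>\rho$ are active, because these move only at multiples of $2^\rho$.

Let $0\leq\mu,\nu\leq m$, put $\rho=\max(\mu,\nu)$, and suppose $s\geq d_\rho$.
We define $E_{\mu\nu}(I):Y_\nu\to Y_\mu$ by moving in turn the registers
$i(t+1),\dots,i(t+s)$, with the requirement that the last move of each active
register leaves it in the format it has in $Y_\mu$. The inactive registers are
narrow both in $Y_\nu$ and in $Y_\mu$, so this makes sense. (If $s=0$, then
$\mu=\nu=0$ and we get the identity.)

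The format of a register between two of its consecutive moves does not affect
the result. Indeed, an operator acting on $R_i$ alone commutes with the moves
of the other registers, and the two choices then insert $M\circ\Id$ and
$U\circ V$, which are equal. It follows that
\begin{equation}\label{compose}
E_{\mu'\mu}(I')E_{\mu\nu}(I)=E_{\mu'\nu}(I\cup I')
\end{equation}
whenever $I'$ begins where $I$ ends and the left-hand side is defined.

To estimate the norm, choose all these intermediate formats wide. Then all the
operators involved are stochastic, except for one $U$ for each active register
$i>\nu$ and one $V$ for each active register $i>\mu$. Hence
\begin{equation}\label{growth}
\|E_{\mu\nu}(I)\|\leq\kappa^{|\mu-\nu|+2(s2^{-\rho}+1)}.
\end{equation}

\emph{Step 2. A functional calculus.}
Let $Z_\mu$ be the space of all functions $f:\{0,\dots,T\}\to Y_\mu$, with the
norm $\sum_t\|f(t)\|$. For $s\geq d_{\max(\mu,\nu)}$ define
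$D^s_{\mu\nu}:Z_\nu\to Z_\mu$ by
\[
(D^s_{\mu\nu}f)(t)=
\begin{cases}
E_{\mu\nu}\big((t-s,t]\big)f(t-s)&\text{if }t\geq s,\\
0&\text{if }t<s.
\end{cases}
\]
If the polynomial $\varphi=\sum_sc_s\zeta^s$ is divisible by
$\zeta^{d_{\max(\mu,\nu)}}$, put $[\varphi]_{\mu\nu}=\sum_sc_sD^s_{\mu\nu}$.
Then $[1]_{00}=\Id$ and, by (\ref{compose}),
\begin{equation}\label{calculus}
[\psi]_{\mu'\mu}[\varphi]_{\mu\nu}=[\psi\varphi]_{\mu'\nu}
\end{equation}
whenever the left-hand side is defined.

\emph{Step 3. The projection.}
Let $Z=Z_0\oplus_1\dots\oplus_1Z_m$, a finite dimensional $\ell_1$-space. For
$0\leq j\leq m$ define $\alpha_j:Z_0\to Z$ and $\beta_j:Z\to Z_0$ by
\begin{align*}
\alpha_jf&=\big([\sigma_{j,0}]_{00}f,\dots,[\sigma_{j,j}]_{j0}f,0,\dots,0\big),\\
\beta_j(f_0,\dots,f_m)&=\sum_{\nu=0}^j[\tau_{j,\nu}]_{0\nu}f_\nu.
\end{align*}
These are well defined by Lemma~\ref{poly}(2). By Lemma~\ref{poly}(1) and
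(\ref{calculus}), $\beta_j\alpha_j=\Id$. So $P_j=\alpha_j\beta_j$ is a
projection on $Z$, and its range $X_j=\alpha_j(Z_0)$ has dimension
$\dim Z_0=(T+1)3^{km}|H|$. We give $X_j$ the norm of $Z$.

Let $|j-j'|\leq1$. The block of $\alpha_j\beta_{j'}$ from $Z_\nu$ to $Z_\mu$ is
$[\sigma_{j,\mu}\tau_{j',\nu}]_{\mu\nu}$ if $\mu\leq j$ and $\nu\leq j'$, and it
is zero otherwise. The polynomial involved has degree at most
$16r^22^{\max(\mu,\nu)}$. By (\ref{growth}) and Lemma~\ref{poly}(3), the norm
of the block is at most
\[
C_r2^{-r|\mu-\nu|}\kappa^{|\mu-\nu|+32r^2+2}
\leq C_r\kappa^{32r^2+2}\,2^{-|\mu-\nu|}.
\]
Adding over $\mu$ we obtain
\begin{equation}\label{bound}
\|\alpha_j\beta_{j'}\|\leq\lambda:=3C_r\kappa^{32r^2+2}\qquad(|j-j'|\leq1).
\end{equation}
This constant depends neither on $m$ nor on $H$. Thus $X=X_m$ satisfies (1) and
(2).

\emph{Step 4. The factorization.}
Let $\imath:Y_m\to Z$ send $y$ to the element of $Z_m$ which takes the value
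$y$ at $t=0$ and vanishes elsewhere. Let $\pi:Z\to Y_m$ be given by
\[
\pi(f_0,\dots,f_m)=\sum_{t=0}^TS_T\cdots S_{t+1}f_m(t),
\]
the empty product being the identity. Both operators are contractions, and
$\pi D^s_{mm}\imath=S_H$ for $d_m\leq s\leq T$. The polynomial
$\sigma_{m,m}\tau_{m,m}$ has degree at most $T$ and its coefficients add up to
$1$. Hence
\[
\pi P_m\imath=\pi[\sigma_{m,m}\tau_{m,m}]_{mm}\imath=S_H,
\]
and (3) holds with $A=P_m\imath$ and $B=\pi|_X$.

\emph{Step 5. Stabilization.}
We use a finite form of Pe\l czy\'nski's decomposition method. The space
$X_0=Z_0$ is isometric to $\ell_1^{\dim X}$. For $j<m$, the operator
$\alpha_{j+1}\beta_j$ maps $X_j$ onto $X_{j+1}$ with inverse
$\alpha_j\beta_{j+1}$, so $d(X_j,X_{j+1})\leq\lambda^2$ by (\ref{bound}). Also,
$d(Z,X_j\oplus_1\ker P_j)\leq3\lambda$. With all sums in the $\ell_1$ sense,
\begin{align*}
X_m\oplus Z^m&\sim X_m\oplus\bigoplus_{j=0}^{m-1}(X_j\oplus\ker P_j)
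=X_0\oplus\bigoplus_{j=0}^{m-1}(X_{j+1}\oplus\ker P_j)\\
&\sim X_0\oplus\bigoplus_{j=0}^{m-1}(X_j\oplus\ker P_j)\sim X_0\oplus Z^m.
\end{align*}
The three isomorphisms have constants at most $3\lambda$, $\lambda^2$ and
$3\lambda$. This is (4), with $l=m\dim Z$.
\end{proof}

\section{Distance to the cube}\label{cube}

It only remains to compare the dimension of $X$ with the bound given by
Lemma~\ref{factor}.

\begin{teor}\label{main}
For every $\delta>0$ there is $\lambda\geq1$ such that, for all sufficiently
large $n$, there is an $n$-dimensional $\PP_\lambda$-space $E_n$ with the
following properties:
\begin{enumerate}
\item If $E_n$ is $K$-isomorphic to a subspace of $\ell_\infty^N$, then
$K^3N\geq n(\log n)^\delta$. In particular,
\[
d(E_n,\ell_\infty^n)\geq(\log n)^{\delta/3}.
\]
\item $d(E_n\oplus_\infty\ell_\infty^l,\ell_\infty^{n+l})\leq9\lambda^4$ for
some $l\in\N$.
\end{enumerate}
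\end{teor}

\begin{proof}
Fix $k$ so large that $(36/35)^k\geq64\cdot4^\delta$, and let $\lambda$ be as
in Proposition~\ref{X}. The constants $C,c>0$ below depend only on $k$.

For each $m$ take $T$ and the schedule as in (\ref{ruler}), take $H$ as in
Section~\ref{girth} with $R=3T^2$, and let $X$ be the space provided by
Proposition~\ref{X}. Its dimension $n_m=(T+1)3^{km}|H|$ satisfies
$\log n_m\leq C4^m$. Given a large $n$, choose $m$ so that
\[
C4^m\leq\log n<C4^{m+1}.
\]
Write $n=qn_m+n'$, with $q\geq1$ and $0\leq n'<n_m$, and put
\[
X'=\ell_1^q(X)\oplus_1\ell_1^{n'},\qquad E_n=(X')^*.
\]
By Proposition~\ref{X}(2), $E_n$ is an $n$-dimensional $\PP_\lambda$-space.
Property (2) follows from Proposition~\ref{X}(4) by taking sums and duals.

Let $\Omega=\{1,\dots,q\}\times\Sigma^m\times H$ and $S=\Id\otimes S_H$. This
is a stochastic operator on $\ell_1(\Omega)$, and
\[
\Lambda(S)^4\leq4^{4k}(T+1)^4(35/27)^{km}
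\]
by (\ref{tensor}) and Proposition~\ref{finite}. By Proposition~\ref{X}(3) we
have $S=BA$, where $A:\ell_1(\Omega)\to X'$ and $B:X'\to\ell_1(\Omega)$ satisfy
$\|A\|\leq\lambda$ and $\|B\|\leq1$.

Suppose that $J:E_n\to\ell_\infty^N$ satisfies $\|e\|\leq\|Je\|\leq K\|e\|$ for
all $e\in E_n$. Then $J^*:\ell_1^N\to X'$ has norm at most $K$, and the image
of the unit ball of $\ell_1^N$ contains the unit ball of $X'$. Lifting the
vectors $Ae_x$ one by one, we get $\tilde A:\ell_1(\Omega)\to\ell_1^N$ with
$J^*\tilde A=A$ and $\|\tilde A\|\leq\lambda$. Lemma~\ref{factor}, applied to
$S=(BJ^*)\tilde A$, gives
\[
q\,4^{km}|H|\leq N\,4^{4k}(T+1)^4(35/27)^{km}(\lambda K)^3.
\]
On the other hand, $n\leq2qn_m=2q(T+1)3^{km}|H|$. Since $T=16r^22^m$,
\[
\frac{K^3N}{n}\geq\frac{(36/35)^{km}}{2\lambda^34^{4k}(T+1)^5}
\geq c\Big(\frac{(36/35)^k}{32}\Big)^m\geq c\,2^m4^{\delta m}.
\]
For large $n$ this exceeds $(C4^{m+1})^\delta$, and hence $(\log n)^\delta$.
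\end{proof}

This disproves $\bigstar$. In what follows $(E_n)$ is the sequence that
corresponds to some fixed $\delta$, completed with $E_n=\ell_\infty^n$ for
small $n$.

Lindenstrauss and Pe\l czy\'nski \cite{LP} proved that the distance from an
$n$-dimensional $\PP_\lambda$-space to $\ell_\infty^n$ is bounded by a function
of $\lambda$ and of its unconditional basis constant. Therefore:

\begin{coro}\label{ubc}
The unconditional basis constants of the $\PP_\lambda$-spaces $E_n$ tend to
infinity.
\end{coro}

Johnson and Schechtman \cite{JS} showed that if $\ell_p^N$ is well isomorphic
to $G\oplus G'$ and $G$ has small dimension, then $G'$ is well isomorphic to
$\ell_p^{\dim G'}$. For $p=\infty$, and by duality for $p=1$, such a statement
cannot hold without a restriction on the dimension, even when $G$ is itself
well isomorphic to $\ell_p^{\dim G}$.

\begin{coro}\label{cancel}
There are a constant $C$, integers $l(n)$ and subspaces
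$G_n\subset\ell_\infty^{n+l(n)}$ such that $d(G_n,\ell_\infty^{l(n)})\leq C$ for
all $n$, while $d(\ell_\infty^{n+l(n)}/G_n,\ell_\infty^n)\to\infty$.
\end{coro}

\begin{proof}
Let $G_n$ be the image of $\ell_\infty^l$ under an isomorphism as in
Theorem~\ref{main}(2). The quotient is $9\lambda^4$-isomorphic to $E_n$.
\end{proof}

\section{Further remarks and open problems}\label{open}

\subsection{Back to ultraproducts}
According to \cite[Theorem 4.3]{accgm}, if an infinite dimensional Banach space
$X$ is complemented in an $M$-space and isomorphic to its square, then
$X\usim\ell_\infty$. Let us first observe that this result implies the same
conclusion without the hypothesis on the square.

\begin{prop}\label{external}
If an infinite dimensional Banach space $X$ is isomorphic to a complemented
subspace of an $M$-space, then $X\usim\ell_\infty$.
\end{prop}

\begin{proof}
The space $c_0(X)$ is isomorphic to its square and to a complemented subspace
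of an $M$-space, so $c_0(X)\usim\ell_\infty$. As in the proof of
\cite[Theorem 4.3]{accgm}, $X$ is an infinite dimensional
$\mathscr L_\infty$-space, so some ultrapower $X_\U$ contains a copy of
$\ell_\infty$. This copy is complemented, whence
$X_\U\sim X_\U\oplus\ell_\infty$. Ultrapowers commute with finite direct sums,
so the relation $\usim$ allows us to replace one summand at a time. Thus
\[
X\usim X_\U\oplus\ell_\infty\usim X\oplus\ell_\infty\usim X\oplus c_0(X)
\sim c_0(X)\usim\ell_\infty.\qedhere
\]
\end{proof}

One might have hoped to reach $\bigstar$ by applying this to an ultraproduct of
finite dimensional $\PP_\lambda$-spaces and then descending to the factors. Our
examples show that no such descent is possible.

\begin{prop}
Let $\U$ be a free ultrafilter on $\N$ and let $E=[E_n]_\U$.
\begin{itemize}
\item $E$ is isomorphic to the range of a projection $[Q_n]_\U$ on a $C$-space
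$[\ell_\infty^{N(n)}]_\U$, and $E\usim\ell_\infty$.
\item If $(L_n)$ is any sequence of Banach lattices, no operator of the form
$[J_n]_\U$ is an isomorphism of $E$ onto $[L_n]_\U$.
\end{itemize}
\end{prop}

\begin{proof}
The identities of the spaces $E_n$ factor through spaces $\ell_\infty^{N(n)}$
with constant $\lambda$. Taking ultraproducts and using
Proposition~\ref{external} we get the first part.

Suppose that $[J_n]_\U$ is an isomorphism onto. For $n$ in a set of $\U$ the
operators $J_n$ are bounded below by a common positive constant, as one sees by
testing on unit vectors that minimize $\|J_nx\|$. They are also onto for $n$ in
a set of $\U$, since otherwise unit vectors at distance $1$ from $J_n(E_n)$
would define a vector outside the range of $[J_n]_\U$. A finite dimensional
Banach lattice has a $1$-unconditional basis, so this contradicts
Corollary~\ref{ubc}.
\end{proof}

\subsection{Complex scalars}
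Theorem~\ref{main} holds for complex spaces, with the same proof. A real matrix
has the same norm on the real and on the complex $\ell_1$-spaces, and
Lemma~\ref{factor} involves only the moduli of the entries of $A$ and $B$.

\subsection{How far from the cube?}
Let $f(\lambda,n)$ be the largest distance from an $n$-dimensional
$\PP_\lambda$-space to $\ell_\infty^n$. For a fixed $k$ our construction cannot
go beyond a power of $\log n$. Indeed, Step~5 gives
$d(X,\ell_1^{\dim X})\leq\lambda^{2m}$, while the girth condition forces
$\dim X\geq|H|\geq2^T$.

\begin{problem}
For fixed $\lambda$, is $f(\lambda,n)$ bounded by a power of $\log n$ as
$n\to\infty$?
\end{problem}

Zippin's theorem and Theorem~\ref{main} show that there is a critical value
$\lambda_0\in(1,\infty)$ such that $\sup_nf(\lambda,n)$ is finite for
$\lambda<\lambda_0$ and infinite for $\lambda>\lambda_0$. We have not tried to
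economize, and the upper bound for $\lambda_0$ given by our proof is enormous.

\begin{problem}
What is the value of $\lambda_0$?
\end{problem}

Finally, the spaces $E_n$ are far from $\ell_\infty^n$ because their unit balls
cannot be approximated by polytopes with few facets. This obstruction says
nothing about projections of proportional rank.

\begin{problem}
Let $E$ be the range of a projection of rank $n$ and norm at most $\lambda$ on
$\ell_\infty^{2n}$. Is $d(E,\ell_\infty^n)$ bounded by a function of $\lambda$?
\end{problem}

\end{document}
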